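\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem*{mainTeo}{Main Theorem}
\newtheorem*{mainLem}{Main Lemma}
\newtheorem*{Claim}{Claim}
\newtheorem{Teo}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{Def}{Definition}
\newtheorem*{Rem}{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bS}{\mathbb S}
\newcommand{\sA}{\mathsf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cbA}{\bar{\mathcal A}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\dimB}{\overline{\dim}_B}

\title{On the isometric classification of quotient Aubry sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

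\begin{document}

\begin{abstract}
We determine which metric spaces are quotient Aubry sets. A compact metric space is isometric to the quotient Aubry set of a $C^\infty$ Tonelli Lagrangian if and only if its upper box dimension is finite. In fact, for every $s$ there is a single smooth Riemannian metric on a torus, as close to a flat one as we wish, whose geodesic flow realizes all compact metric spaces of upper box dimension less than $s$ as the cohomology class varies. For smooth mechanical Lagrangians and the zero class, the spaces that occur are exactly those of box dimension zero.
\end{abstract}

\maketitle

\section{Introduction.}

The quotient Aubry set of a Tonelli Lagrangian is a compact metric space. Its points are the static classes into which the minimizing dynamics splits, and its distance is the action of a round trip between two classes. It comes from Mather's work on connecting orbits \cite{Mather93}, where one would like it to be small. Its size also governs the semicontinuity of the Aubry set \cite{Bernard10}.

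Much work has gone into finding restrictions on this space. Mather \cite{Mather03} proved that it is totally disconnected in low dimension. Sorrentino \cite{Sorrentino} proved the same, in any dimension $d$, for mechanical and symmetrical Lagrangians of class $C^{2d-2}$ and the zero cohomology class. Fathi, Figalli and Rifford \cite{FFR} showed that, for smooth Lagrangians, its one-dimensional Hausdorff measure vanishes if $d\leq 3$, and that the part coming from fixed points and periodic orbits always has Hausdorff dimension zero. It is finite for generic Lagrangians \cite{BC} and generic geodesic flows \cite{CM}, and it is a point for geodesic flows of orientable manifolds with non-negative Ricci curvature \cite{CW}.

The known large examples have finite regularity. Besides the metrics of Burago, Ivanov and Kleiner \cite{BIK}, there are Mather's potentials of class $C^{2d-3,1-\e}$, whose quotient is an interval \cite{Mather04}. There is also a construction of Fathi, reported in \cite{Sorrentino}, which gives every compact doubling space up to a bi-Lipschitz map. Mather asked whether the quotient is totally disconnected for all $C^\infty$ Lagrangians (see \cite{Mather04,FFR}). Sorrentino asked, more broadly, how its dimension is related to the regularity of the Lagrangian and to the dimension of the manifold.

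In this article we find all the spaces that occur, up to isometry. An estimate of Mather implies that a quotient Aubry set has finite upper box dimension. We show that \emph{this is the only restriction}, even for $C^\infty$ geodesic flows. Moreover, one need not change the Lagrangian in order to change the space. One nearly flat metric, on a torus of dimension at most $C(1+s)$, realizes every compact metric space of upper box dimension less than $s$. The linear growth in $s$ is optimal. In particular Mather's question has a negative answer, and no weaker property of the quotient can replace total disconnectedness, unless it holds for all compact spaces of finite box dimension.

We also complete the picture in the mechanical setting of \cite{Sorrentino}, where regularity does matter. For the zero class, potentials of any given finite regularity produce exactly the spaces of finite upper box dimension, whereas $C^\infty$ potentials produce exactly those of box dimension zero.

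There are two difficulties in the smooth case. First, a smooth potential is too flat near a Cantor set of zeros to keep its points apart at a polynomial cost. We let the dynamics do this instead, by magnifying the digits of a point and testing them over and over. Second, the distances in a general metric space contain too much information, at each scale, to be written directly into a smooth function. We write them with extremely small amplitude, in regions which take an extremely long time to cross. We use the Lagrangians of Ma\~n\'e \cite{Mane} and the conjugation method of Anosov and Katok \cite{AK}. Reading digits with an affine horseshoe, undoing a computation, and interleaving tests of all lengths are ideas from the theory of computation \cite{Moore,Bennett,Hooper}. The counter in section \ref{secdelay} is a discrete relative of Whitney's arc \cite{Whitney}.

\section{The quotient Aubry set and its box dimension.}

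Let $M$ be a closed connected Riemannian manifold and $L:{\rm T}M\to\R$ a \emph{Tonelli Lagrangian}, that is, a $C^2$ function which is superlinear and has positive definite Hessian in each fiber. Let $\eta$ be a closed $1$-form of class $c\in H^1(M;\R)$. Denote by $h_t(x,y)$ the infimum of $\int (L-\eta)$ over the piecewise $C^1$ paths from $x$ to $y$ of duration $t$. There is a unique constant $\alpha(c)$ such that $h_t+\alpha(c)t$ stays bounded as $t\to+\infty$. These functions converge uniformly to the \emph{Peierls barrier} $h$, which is Lipschitz and satisfies the triangle inequality \cite{Fathi}.

\begin{Def}
The \emph{Aubry set} is $\cA_{L,c}=\{x:\,h(x,x)=0\}$. The \emph{quotient Aubry set} $\cbA_{L,c}$ is the metric space associated to the pseudometric $\delta_c(x,y)=h(x,y)+h(y,x)$ on $\cA_{L,c}$. Its points are the \emph{static classes}.
\end{Def}

We shall use two standard facts. Each static class contains the projected support of an invariant probability measure of average action $-\alpha(c)$ (see \cite{CI,Fathi}). Moreover (\cite{Mather93}, \cite[Proposition 2.3]{FFR}),
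\begin{equation}\label{quad}
\delta_c(x,y)\leq C\,d(x,y)^2\qquad\text{for } x,y\in\cA_{L,c}.
\end{equation}

All our metric spaces are non-empty. If $X$ is compact and $N_X(\e)$ is the least number of balls of radius $\e$ that cover it, its \emph{upper box dimension} is
$$\dimB X=\limsup_{\e\to0}\frac{\log N_X(\e)}{\log(1/\e)}.$$

\begin{Prop}\label{upper}
Let $d=\dim M$.
\begin{itemize}
\item[i)] For every $L$ and $c$, $\dimB\cbA_{L,c}\leq d/2$.
\item[ii)] If $L=\frac12\|v\|^2+U(x)$ with $U\in C^r$, $r\geq2$, then $\dimB\cbA_{L,0}\leq 2d/(r+2)$.
\end{itemize}
\end{Prop}

\begin{proof}
Part i) follows from (\ref{quad}). For ii) we argue as in Yomdin's quantitative Sard theorem; the corresponding bound for the Hausdorff dimension is in \cite{FFR}. We need the following fact \cite[Chapter 4]{YC}. If $p$ is a polynomial of degree at most $r$ and $Q\subset\R^d$ is a closed cube of side $\ell$, then $\{p\leq0\}\cap Q$ has at most $C(d,r)$ components, and two points of a component are joined within it by a curve of length at most $C(d,r)\ell$.

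Normalize $\min U=0$, so that $\alpha(0)=0$ and $\cA_{L,0}=\{U=0\}$. Cover $M$ by $O(\ell^{-d})$ coordinate cubes of side $\ell$. On each of them $|U-p|\leq C\ell^r$ for a Taylor polynomial $p$, so
$$\{U=0\}\subset\{p\leq C\ell^r\}\subset\{U\leq 2C\ell^r\}.$$
Running along the above curves with speed $\ell^{r/2}$, we see that two zeros of $U$ in the same component of the middle set have $\delta_0=O(\ell^{1+r/2})$. Thus $O(\ell^{-d})$ sets of diameter $O(\ell^{1+r/2})$ cover the quotient.
\end{proof}

The next proposition turns parameters into cohomology classes. We write $\T=\R/\Z$.

\begin{Prop}\label{cyclic}
Let $\hat L$ be a Tonelli Lagrangian on $M\times\T^2$ whose Hamiltonian $\hat H(x,p,\mu)$ does not depend on $\varphi\in\T^2$; here $\mu$ is the momentum conjugate to $\varphi$. Fix $\mu\in\R^2$ and let $L$ be the Lagrangian of $\hat H(\cdot,\cdot,\mu)$ on $M$. Then $\cbA_{\hat L,[\mu\cdot d\varphi]}$ is isometric to $\cbA_{L,0}$.
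\end{Prop}

\begin{proof}
By duality, $L(x,v)=\min_w(\hat L(x,v,w)-\mu\cdot w)$. Hence projecting a path does not increase its action, and each path in $M$ has a lift with the same action and any initial angle. Therefore the two critical values agree and
$$h(x,y)=\min_{\varphi'}\hat h\big((x,\varphi),(y,\varphi')\big).$$
In particular the Aubry set of $\hat L$ projects into $\cA_{L,0}$.

Let $x\in\cA_{L,0}$ and $g(\varphi)=\hat h((x,0),(x,\varphi))$. This function is continuous, non-negative and subadditive, and it has a zero. The multiples of this zero return arbitrarily close to $0$, so $g(0)=0$ and $\{x\}\times\T^2$ lies in the Aubry set. By (\ref{quad}), $g(\varphi)\leq k\,g(\varphi/k)\leq C|\varphi|^2/k$ for all $\varphi\in\R^2$ and $k\geq 1$. Thus $g\equiv0$, and $\hat h((x,\varphi),(y,\varphi'))=h(x,y)$ on $\cA_{L,0}\times\T^2$.
\end{proof}

Our constructions use the Lagrangians
$$L_{Z,V}(x,v)=\tfrac12\|v-Z(x)\|^2+V(x),\qquad V\geq0,$$
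where $Z$ is a vector field. Their Hamiltonians are $\frac12\|p\|^2+\langle p,Z\rangle-V$. A \emph{null orbit} is a complete orbit of $Z$ contained in $\{V=0\}$, and its points are \emph{null points}. Let $\Phi(x,y)$ be the infimum of the action over the paths from $x$ to $y$, of any duration. We say that something can be done \emph{for free} if it can be done with arbitrarily small action, and we write $x\sim y$ if $\Phi(x,y)=\Phi(y,x)=0$. The following observations will be used repeatedly.
\begin{itemize}
\item A unit speed geodesic of length $\ell$ has action at most $C\ell$, where $C$ depends only on $\sup\|Z\|$ and $\sup V$.
\item On a flat torus, let $\s$ be a coordinate along which $Z$ has no component. A path of duration $t$ on which $\s$ changes by $\ell$ has $\int\frac12\dot\s^2\geq \ell^2/2t$, with equality for uniform motion. If $V\geq v_0$ along it, its action is at least $\ell\sqrt{2v_0}$.
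\item Replacing $(Z,V)$ by $(\nu Z,\nu^2V)$, with $\nu>0$, multiplies $\Phi$ by $\nu$.
\end{itemize}

\begin{Prop}\label{null}
Suppose that $L=L_{Z,V}$ has a null orbit. Then $\cbA_{L,0}$ is the metric space associated to the set of recurrent null points, with the pseudometric $\Phi(x,y)+\Phi(y,x)$.
\end{Prop}

\begin{proof}
Since $L\geq0$ and there is a null orbit, $\alpha(0)=0$. We have $\Phi\leq h$ and $h(x,y)\leq h(x,x)+h_t(x,y)$, so $h=\Phi$ on the Aubry set. A recurrent null point is in the Aubry set, because long pieces of its orbit can be closed by short geodesics. Finally, each static class carries an invariant measure with $\int L=0$. Its support projects to a union of null orbits, which contains a recurrent point.
\end{proof}

\section{The main results.}

\begin{mainTeo}
There is an absolute constant $C$ with the following property. For every $s>0$ there is a $C^\infty$ Riemannian metric on a torus $\T^d$, with $d\leq C(1+s)$, whose kinetic energy $L$ is universal in this sense: every compact metric space $X$ with $\dimB X<s$ is isometric to $\cbA_{L,c}$ for some $c\in H^1(\T^d;\R)$. The metric can be taken arbitrarily $C^\infty$-close to a flat one.
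\end{mainTeo}

By proposition \ref{upper}, this would be impossible with $d<2s$. Together, the two statements give the classification.

\begin{Cor}[Isometry types]
For a compact metric space $X$, the following are equivalent:
\begin{itemize}
\item[i)] $X$ is isometric to a quotient Aubry set of a Tonelli Lagrangian;
\item[ii)] $X$ is isometric to a quotient Aubry set of a $C^\infty$ geodesic flow on a torus;
\item[iii)] $\dimB X<+\infty$.
\end{itemize}
\end{Cor}

The covering dimension never exceeds the upper box dimension, and a compact metrizable space of finite covering dimension embeds in a Euclidean space \cite{HW}. Hence:

\begin{Cor}[Topological types]
A compact metrizable space is homeomorphic to a quotient Aubry set of a $C^\infty$ Tonelli Lagrangian if and only if its covering dimension is finite.
\end{Cor}

For mechanical Lagrangians $L=\frac12\|v\|^2+U(x)$ and the zero class, the answer depends on the regularity.

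\begin{Teo}[Mechanical Lagrangians]\label{mech}
Let $X$ be a compact metric space.
\begin{itemize}
\item[i)] Let $r\geq2$ be an integer. Then $X$ is isometric to $\cbA_{L,0}$ for a mechanical Lagrangian with $C^r$ potential if and only if $\dimB X<+\infty$.
\item[ii)] $X$ is isometric to $\cbA_{L,0}$ for a $C^\infty$ mechanical Lagrangian if and only if $\dimB X=0$. In this case the manifold can be taken to be a flat $3$-torus.
\end{itemize}
\end{Teo}

Both theorems rest on the same scheme, which we now set up. Our tori are products of circles, not always of equal length, with the product metric.

Let $\sA=\{0,1\}^n$. For $a\in\sA^\N$, let $a|j$ be the word $a_1\ldots a_j$.

\begin{Lem}\label{coding}
If $X$ is compact, $\dimB X<+\infty$ and $n\geq1$, there is a surjection $\pi:\sA^\N\to X$ such that, for every $s>\dimB X$ and $j\geq0$,
$$a|j=b|j\quad\Longrightarrow\quad d_X(\pi a,\pi b)\leq C_s\,2^{-nj/4s}.$$
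\end{Lem}

\begin{proof}
For $i\geq0$, let $r_i$ be the least radius for which $2^{n2^i}$ closed balls cover $X$. Then $r_i=O(2^{-n2^i/s})$. Label the centers of these balls by the words of length $2^i$. The letters of $a$ in positions $2^i,\ldots,2^{i+1}-1$ then name a center $x_i$. Put $p_0=x_0$. For $i\geq 1$ put $p_i=x_i$ if $d_X(x_i,p_{i-1})\leq2r_{i-1}$, and $p_i=p_{i-1}$ otherwise. Let $\pi a=\lim p_i$.

A given $x\in X$ is obtained by naming centers with $d_X(x_i,x)\leq r_i$. If $2^{i+1}-1\leq j<2^{i+2}-1$, the word $a|j$ determines $p_i$, and $d_X(\pi a,p_i)\leq2\sum_{l\geq i}r_l=O(2^{-nj/4s})$.
\end{proof}

For a finite or infinite word $w$, put $\iota(w)=\sum_j10^{-j}w_j\in\T^n$. If $w$ has length $j\geq1$, its \emph{cell} $Q(w)$ and its \emph{core} $Q'(w)$ are
$$Q(w)=\{|\xi-\iota(w)|_\infty<2\cdot10^{-j-1}\},\qquad Q'(w)=\{|\xi-\iota(w)|_\infty<1.5\cdot10^{-j-1}\}.$$
The cell of the empty word is $\T^n$. Cells shrink when the word is extended. Distinct words of length $j$ have centers at least $10^{-j}$ apart, and $|\iota(a)-\iota(a|j)|_\infty\leq 10^{-j}/9$. We can therefore fix the following smooth functions $\T^n\to[0,1]$, with $C^r$ norms $O(10^{rj})$ for each $r$:
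\begin{itemize}
\item for the words $w$ of length $j$, functions $\chi_w$ with disjoint supports and $\chi_w=1$ on $Q(w)$;
\item given a closed set $\Sigma\subset\sA^\N$, a function $U_j$ which vanishes on $\iota(\Sigma)$ and equals $1$ outside the cores $Q'(a|j)$, $a\in\Sigma$.
\end{itemize}

\begin{Def}
Let $\Sigma\subset\sA^\N$ be closed and non-empty, and let $\e_1\geq\e_2\geq\ldots$ be positive numbers tending to $0$. A \emph{memory} for $\Sigma$ of \emph{strength} $(\e_j)$ is a Lagrangian $L_{Z,V}$ on a torus $P=\T^n\times P'$, with first coordinate $\xi\in\T^n$, such that:
\begin{itemize}
\item[(M1)] for each $a\in\Sigma$ there is a null orbit on which $\xi\equiv\iota(a)$;
\item[(M2)] along a path of action $A$ and duration $t$ with $A+1/t\leq\e_j$, the point $\xi$ stays in a single cell $Q(a|j)$, with $a\in\Sigma$.
\end{itemize}
\end{Def}

Let $\cN_a$ be the union of the null orbits on which $\xi\equiv\iota(a)$. It is compact and invariant. By (M2), every null orbit lies in some $\cN_a$ with $a\in\Sigma$.

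Call $\Sigma$ \emph{Markov} if it is non-empty and is defined by conditions $(a_{j-1},a_j)\in R_j$, $j\geq2$, for some sets $R_j\subset\sA^2$.

\begin{mainLem}
There is an absolute constant $0<\kappa\leq1/100$ with the following property. For every $n$ there are $c_0>0$ and a smooth vector field $Z$, on a torus $P$ of dimension $5n+4$, such that each Markov set $\Sigma\subset\sA^\N$ has a memory $L_{Z,V}$ of strength $\e_j=c_0\kappa^j$. The potentials $V$ lie in a bounded subset of $C^\infty(P)$.
\end{mainLem}

This is proved in section \ref{secmain}. It is essential that $\kappa$ does not depend on $n$.

We now couple two copies of a memory, in such a way that either can be rewritten while the other is protected. Let $\bS=\R/10\Z$. Fix a smooth $\rho:\bS\to[0,1]$ which equals $1$ on $[-2,4]$ and vanishes exactly at $-3$. Fix a smooth even $\beta\geq0$ on $\bS$ which vanishes exactly on $[-3,3]$ and satisfies $\int_3^4\sqrt{2\beta}\geq1$.

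Let $N$ be a torus, possibly a point. A \emph{relay} is a Lagrangian on $P\times P\times\bS\times N$, with coordinates $(x_-,x_+,\s,z)$, of the form
\begin{align*}
L&=\sum_\pm\Big(\tfrac12|\dot x_\pm-\rho(\pm\s)Z(x_\pm)|^2+\rho(\pm\s)V(x_\pm)\Big)+\beta(\s)+K,\\
K&=\tfrac12\dot\s^2+\tfrac12|\dot z-E(\s,z)|^2+W(\xi_-,\xi_+,\s,z).
\end{align*}
Here $\xi_\pm$ is the first coordinate of $x_\pm$, and $E$ and $W\geq0$ vanish for $\s\notin(0,1)$. A \emph{crossing} is a path along which $\s$ stays in $[0,1]$ and goes from one endpoint to the other, in either direction. For $a,b\in\Sigma$, let $K_{a,b}$ be the Lagrangian in $(\s,z)$ obtained by putting $\xi_-=\iota(a)$ and $\xi_+=\iota(b)$ in $K$. Finally, let
$$\cR_a^\pm=\{\s=\pm3,\ x_\pm\in\cN_a\},\qquad \cR_a=\cR_a^-\cup\cR_a^+.$$
These sets are compact unions of null orbits.

\begin{Lem}\label{relay}
Consider a relay built from a memory of strength $(\e_j)$.
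\begin{itemize}
\item[i)] Let $p\in\cR_a^-$ and $q\in\cR_b^+$. If $K_{a,b}$ has a crossing of action $A$ from $0$ to $1$, then $\Phi(p,q)\leq A$. If it has one from $1$ to $0$, then $\Phi(q,p)\leq A$.
\item[ii)] Let $D\leq1$ be a pseudometric on $\Sigma$, and let $\vartheta\geq0$. Assume, for all $a,b\in\Sigma$ and $j\geq0$, that $D(a,b)\leq\e_{j+1}/4$ if $a|j=b|j$, and that
\begin{equation}\label{toll}
\int K\geq D(a,b)-\tfrac14\e_{j+1}-\vartheta
\end{equation}
on each crossing along which $(\xi_-,\xi_+)\in Q(a|j)\times Q(b|j)$. Then each path of duration $t$ from $\cR_a$ to $\cR_b$ has action at least $D(a,b)-\vartheta\sqrt t$.
\item[iii)] Assume the hypotheses of {\rm ii)} with $\vartheta=0$. Assume also, for all $a,b\in\Sigma$, that:
\begin{itemize}
\item[--] $K_{a,b}=K_{b,a}$, and the infimum of its action over crossings is $D(a,b)$;
\item[--] $K_{a,a}$ can be crossed for free in both directions;
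\item[--] each zero of the potential of $K_{a,b}$ in $[0,1]\times N$ can be joined for free to and from one of the two sets $\{\s=0\}$, $\{\s=1\}$.
\end{itemize}
Then $\cbA_{L,0}$ is the metric space associated to $(\Sigma,2D)$.
\end{itemize}
\end{Lem}

\begin{proof}
i) A path in $[-3,3]\times N$ can be \emph{lifted} by solving $\dot x_\pm=\rho(\pm\s)Z(x_\pm)$ with $(x_-,x_+)\in\cN_a\times\cN_b$. The action of the lift is the $K_{a,b}$-action of the path.

Extend the given crossing, by uniform motions of $\s$ of duration $T$, to a path from $\s=-3$ to $\s=3$, and lift it. Before it, spend a time $T$ at $\s=-3$: here $x_-$ follows its null orbit from $p$, while $x_+$ and $z$ move uniformly to the required positions. After it, spend a time $T$ at $\s=3$: here $x_+$ follows its null orbit, while $x_-$ and $z$ move uniformly to their values at $q$. Since $\cN_b$ is invariant, the lift can be chosen so that $x_+$ also ends at its value at $q$. The total action is $A+O(1/T)$. The other direction is treated in the same way.

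ii) We may assume that the action is less than $1$, so that $|\s|<4$ throughout. Consider the successive times at which $\s$ first reaches the end of $[-2,2]$ opposite to the side it visited last. Going back from each of them to the last visit of the other end, we get consecutive time intervals $I_1,\ldots,I_m$ on which $\s$ traverses $[-2,2]$, in alternating directions. Since $(4m)^2/2t\leq1$, we have $m\leq\sqrt t$.

Prolong the path at both ends by null orbits, on long intervals $I_0$ and $I_{m+1}$. For $0\leq i\leq m$, let $J_i$ be the smallest interval containing $I_i\cup I_{i+1}$. On these intervals we have, alternately, $\s\leq2$ and $\s\geq-2$. So on $J_i$ one copy of the memory has $\rho=1$; call $A_i$ its action there. The copies alternate, and $J_i$, $J_{i+2}$ do not overlap, so no action is counted twice.

Put $e_i=A_i+1/|J_i|$. Let $j_i$ be the largest $j$ with $e_i\leq\e_j$, or $0$ if there is none. Then $\e_{j_i+1}<e_i$, and by (M2) this copy stays in a cell $Q(a^i|j_i)$ during $J_i$, with $a^i\in\Sigma$. If $m\geq1$, we can take $a^0=a$ and $a^m=b$. For $1\leq i\leq m$, the interval $I_i$ contains a crossing; let $B_i$ be the integral of $K$ over it. By (\ref{toll}) with $j=\min(j_{i-1},j_i)$,
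$$B_i\geq D(a^{i-1},a^i)-\tfrac14(e_{i-1}+e_i)-\vartheta.$$
Summing, we get
$$D(a,b)-m\vartheta\leq\sum_{i=1}^m B_i+\frac12\sum_{i=0}^m e_i\leq\sum_{i=0}^mA_i+\sum_{i=1}^m\Big(B_i+\frac1{2|I_i|}\Big)+\frac1{2|I_0|}.$$
This also holds if $m=0$, since then $a|j_0=b|j_0$. In $I_i$, before the crossing starts, $|\s|$ goes from $2$ to $1$, which contributes at least $1/(2|I_i|)$ to $\int K$. Thus the right-hand side is at most the action plus $1/(2|I_0|)$. Now let $|I_0|\to+\infty$.

iii) By i), applied to $K_{a,a}$, all points of $\cR_a$ are equivalent under $\sim$. Next, $\Phi\leq D(a,b)$ on $\cR_a\times\cR_b$: apply i) to $K_{a,b}$ if a nearly optimal crossing goes from $0$ to $1$, and to $K_{b,a}$ if it goes the other way. By ii),
\begin{equation}\label{exact}
\Phi=D(a,b)\qquad\text{on }\cR_a\times\cR_b.
\end{equation}
Each $\cR_a$ contains a recurrent null point. By proposition \ref{null}, it remains to show that each null point $p$ is equivalent to a point of some $\cR_a$.

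On a null orbit, $\s$ is a constant in $[-3,3]$. If $\s=\pm3$, then $p$ belongs to some $\cR_a^\pm$. Otherwise $\rho(\s)$ and $\rho(-\s)$ are positive. Then $(x_-,x_+)\in\cN_a\times\cN_b$ for some $a,b$, and $(\s,z)$ is a zero of the potential of $K_{a,b}$. This zero can be joined for free to and from one of the sets $\{\s=\pm3\}$. Lifting these paths, with $p$ as initial or final point, shows that $p$ is equivalent to the points of $\cR_a$ or to those of $\cR_b$.
\end{proof}

In the mechanical case a memory without dynamics is enough.

\begin{proof}[Proof of Theorem \ref{mech}]
The conditions are necessary by proposition \ref{upper}. Conversely, let $\Sigma=\sA^\N$, take $\pi$ from lemma \ref{coding}, and put $D(a,b)=d_X(\pi a,\pi b)/2\nu$, with $\nu$ so large that $D\leq1$. Let $\omega_j$ be the maximum of $D(a,b)$ over $a|j=b|j$. In case i), we take $n$ so large that $\omega_j=O(10^{-(r+2)j})$. In case ii), we take $n=1$, and this estimate holds for every $r$.

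Put $\e_{j+1}=8\omega_j+e^{-j^2}$, $P=\T^n$, $Z=0$ and
$$V=\sum_{j\geq1}10^{2j+4}\e_j^2\,U_j\in C^r.$$
This is a memory of strength $(\e_j)$. Indeed, a path of duration at least $1/\e_j$ and action at most $\e_j$ must meet a core of length $j$. Travelling between this core and the boundary of its cell would cost at least $\frac12 10^{-j-1}\cdot10^{j+2}\e_j>\e_j$.

Let $D_j(a,b)$ be the minimum of $D(a',b')$ over $a'|j=a|j$ and $b'|j=b|j$. It is a function of two words of length $j$. It is non-decreasing in $j$, with $D_0=0$ and $0\leq D-D_j\leq2\omega_j$. Hence
$$f(\xi_-,\xi_+)=\sum_{j\geq1}\ \sum_{v,w\in\sA^j}(D_j-D_{j-1})(v,w)\,\chi_v(\xi_-)\chi_w(\xi_+)$$
is $C^r$. We have $f\geq D_j(a,b)$ on $Q(a|j)\times Q(b|j)$, and $f(\iota(a),\iota(b))=D(a,b)$.

Let $N$ be a point and $W=\frac12f^2g(\s)^2$, where $g\geq 0$ is smooth, is positive exactly on $(0,1)$, and has integral $1$. Then $K\geq fg|\dot\s|$, which gives (\ref{toll}) with $\vartheta=0$. The infimum for the crossings of $K_{a,b}$ is $D(a,b)$, in both directions. Its potential vanishes either identically or only at the ends of $[0,1]$. So lemma \ref{relay} iii) applies. This relay is a mechanical Lagrangian on a torus of dimension $2n+1$. After multiplying its potential by $\nu^2$, its quotient Aubry set is $X$.
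\end{proof}

When $\dimB X>0$, neither $V$ nor $f$ can be expected to be smooth. The Main Lemma replaces $V$. The following proposition, proved in section \ref{secdelay}, allows us to replace $f$.

\begin{Prop}[Delay lines]\label{delay}
There are a torus $N$, a constant $0<c_1\leq1$ and, for each integer $T\geq1$, a smooth Lagrangian
$$K_T=\tfrac12\dot\s^2+\tfrac12|\dot z-E_T(\s,z)|^2+W_T(\s,z)$$
on $\R\times N$, with the following properties:
\begin{itemize}
\item[i)] $E_T$ and $W_T\geq0$ vanish for $\s\notin(0,1)$, and each of their $C^r$ norms is bounded independently of $T$;
\item[ii)] within $[0,1]\times N$, any zero of $W_T$ can be joined for free to any other;
\item[iii)] every crossing of duration at most $T$ has action at least $c_1$.
\end{itemize}
\end{Prop}

\begin{proof}[Proof of the Main Theorem]
Let $n$ be the least integer with $2^{-n/4s}\leq\kappa$. Take the memory for $\Sigma=\sA^\N$ given by the Main Lemma.

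\smallskip
\emph{Step 1. Delay lines in series.}
Let $T_k\geq 1$ be integers, to be fixed in step 3. Put $\s_i=1-1/i$ and $\ell_k=\s_{2k+1}-\s_{2k}$. Let $K^0$ be the Lagrangian in $(\s,z)$ with drift and potential
$$E=\sum_{k\geq1}2^{-k}E_{T_k}\Big(\frac{\s-\s_{2k}}{\ell_k},z\Big),\qquad W^0=\sum_{k\geq1}4^{-k}W_{T_k}\Big(\frac{\s-\s_{2k}}{\ell_k},z\Big).$$
These series converge in $C^\infty$, because $\sum2^{-k}\ell_k^{-r}<+\infty$ for all $r$.

Take a path in $[\s_{2k},\s_{2k+1}]\times N$, rescale $\s$ to $[0,1]$, and multiply time by $2^{-k}$. The $K^0$-action of the old path lies between $2^{-k}\ell_k^2$ and $2^{-k}$ times the $K_{T_k}$-action of the new one. This has two consequences.
\begin{itemize}
\item[(a)] Any two zeros of $W^0$ in $[0,\s_i]\times N$ can be joined for free within this set. The same holds in $[0,1]\times N$, since a move between $\s_i$ and $1$ costs $O(1/i)$.
\item[(b)] Crossing $[\s_{2k},\s_{2k+1}]$ in time at most $T_k$ costs at least $c_24^{-k}$. Here $c_2=c_1\inf_k2^k\ell_k^2\in(0,1)$ does not depend on the $T_k$.
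\end{itemize}

Fix smooth functions $0\leq g_k(\s)\leq1$, positive exactly on $(\s_{2k-1},\s_{2k+2})$ and equal to $1$ on $[\s_{2k},\s_{2k+1}]$. For a sequence $\theta$ with $0\leq\theta_k\leq1/T_k$, let $F(\theta)$ be the infimum of the action of $K^0+\sum\theta_kg_k$ over all crossings. Finite sequences are completed by zeros. By (a), $F(0)=0$.

\begin{Claim}
The function $F(\theta_1,\ldots,\theta_k)$ is continuous in $\theta_k$, and
$$F(\theta_1,\ldots,\theta_{k-1},1/T_k)\geq F(\theta_1,\ldots,\theta_{k-1})+c_24^{-k},\qquad F(\theta)=\lim_kF(\theta_1,\ldots,\theta_k).$$
\end{Claim}

As a function of $\theta_k\geq0$, $F$ is an infimum of non-decreasing affine functions. It is therefore concave, non-decreasing and upper semicontinuous, hence continuous. For the other assertions we consider crossings from $0$ to $1$. In the other direction, first visits are replaced by last visits.

Cut a crossing at its first visit to $\s_{2k}$. The functions $g_1,\ldots,g_{k-1}$ vanish beyond this point. So, for the sequence $(\theta_1,\ldots,\theta_{k-1})$, the first part can be completed for free to a crossing, and its action is at least $F(\theta_1,\ldots,\theta_{k-1})$. The second part crosses $[\s_{2k},\s_{2k+1}]$. If $\theta_k=1/T_k$, this costs at least $c_24^{-k}$: by (b) if it takes time at most $T_k$, and because of the term $\theta_kg_k$ otherwise. This proves the inequality.

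Finally, stop a crossing at its first visit to $\s_{2k+1}$ and complete it at unit speed. This shows that $F(\theta)\leq F(\theta_1,\ldots,\theta_k)+O(1/k)$. Since $F$ is monotone, the claim follows.

By the claim and the intermediate value theorem, we obtain:
\begin{itemize}
\item[(c)] If $0=d_0\leq d_1\leq\ldots$ and $d_k-d_{k-1}\leq c_24^{-k}$, there are $\theta_k\in[0,1/T_k]$, depending only on $d_1,\ldots,d_k$, such that $F(\theta_1,\ldots,\theta_k)=d_k$ and $F(\theta)=\lim d_k$. Choosing the least solution at each step, we have $\theta_k=0$ if and only if $d_k=d_{k-1}$.
\end{itemize}

\smallskip
\emph{Step 2. Tables of distances.}
Put $\omega_k=c_3\kappa^k$, where $c_3=\min(c_0\kappa,c_2)/16$. Let $\cD$ be the set of pseudometrics $D$ on $\Sigma$ such that $D(a,b)\leq\omega_k$ whenever $a|k=b|k$, for all $k\geq0$. By lemma \ref{coding}, every compact $X$ with $\dimB X<s$ is the metric space associated to $(\Sigma,2\nu D)$, for some $D\in\cD$ and $\nu>0$.

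For $D\in\cD$, let $m_k(a,b)$ be the minimum of $D(a',b')$ over $a'|k=a|k$ and $b'|k=b|k$. Put
$$\tilde D_k=\omega_k\big(\lfloor m_k/\omega_k\rfloor-1\big),\qquad D_k=\max(\tilde D_k,0).$$
Since $D-2\omega_k\leq m_k\leq D$, we have $D-4\omega_k<\tilde D_k\leq D-\omega_k$. In particular $\tilde D_k<\tilde D_{k+1}$. Thus $D_k(a,b)$ is symmetric and depends only on $a|k$ and $b|k$. It starts from $D_0=0$, increases strictly once it is positive, and tends to $D(a,b)$. Moreover $D_k-D_{k-1}\leq4\omega_{k-1}\leq c_24^{-k}$, so (c) applies to $d_k=D_k(a,b)$.

Call $\mathbf t=(D_1,\ldots,D_k)$ the $k$-th \emph{table} of $D$. As $D$ ranges over $\cD$, there are finitely many $k$-th tables. Assign to them disjoint non-degenerate closed intervals $I(\mathbf t)\subset(0,1)\subset\R/\pi\Z$, each contained in the interval of the preceding table. For each $k$, choose smooth functions $0\leq\chi_{\mathbf t}(\lambda)\leq1$ with disjoint supports, equal to $1$ near $I(\mathbf t)$. For each $D$, choose a point $\lambda_D$ that lies in the intervals of all its tables. None of these choices involves the $T_k$.

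\smallskip
\emph{Step 3. One family of relays.}
For a $k$-th table $\mathbf t$ and $v,w\in\sA^k$, let $\theta_k(\mathbf t,v,w)$ be the number given by (c). Define
$$U(\lambda,\xi_-,\xi_+,\s)=\sum_{k\geq1}g_k(\s)\sum_{\mathbf t,v,w}\theta_k(\mathbf t,v,w)\,\chi_{\mathbf t}(\lambda)\chi_v(\xi_-)\chi_w(\xi_+).$$
The $k$-th term is a combination of finitely many fixed functions, with coefficients in $[0,1/T_k]$. We fix $T_k$ so large that every such combination has $C^{k+2}$ norm at most $2^{-k-2}$. Then $U$ is smooth, $|\partial_\lambda^2U|\leq1/4$, and $\partial_\lambda U=0$ at each $\lambda_D$. Since $t^2/8\leq\frac12\sin^2t$ for $|t|\leq\pi/2$, it follows that
\begin{equation}\label{pin}
|U(\lambda,\cdot)-U(\lambda_D,\cdot)|\leq\tfrac12\sin^2(\lambda-\lambda_D).
\end{equation}

Consider the relay with drift $E$ and $W=W^0+U(\lambda,\cdot)$. It has the form $L_{\mathcal Z,\mathcal V(\lambda,\cdot)}$ on $M=P\times P\times\bS\times N$, where $\mathcal Z$ does not depend on $\lambda$. Let us check the hypotheses of lemma \ref{relay} iii) for $\lambda=\lambda_D$. Note that $4\omega_j\leq\e_{j+1}/4$.

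Fix $a,b$, and let $\theta$ be associated by (c) to $d_k=D_k(a,b)$. On $Q(a|j)\times Q(b|j)$ we have $U\geq\sum_{k\leq j}\theta_kg_k$. A crossing in these cells therefore has
$$\int K\geq F(\theta_1,\ldots,\theta_j)=D_j(a,b)\geq D(a,b)-\tfrac14\e_{j+1}.$$
Next, $K_{a,b}=K_{b,a}=K^0+\sum\theta_kg_k$, and $F(\theta)=D(a,b)$. If $D(a,b)=0$, then $K_{a,b}=K^0$, and (a) gives the remaining hypotheses. Otherwise, there is $k_0$ such that $\theta_k>0$ exactly for $k\geq k_0$. The zeros of the potential then lie in $\{\s=1\}$ or in $\{\s\leq\s_{2k_0-1}\}$. On the latter set $K_{a,b}=K^0$, and (a) applies again.

So, for $\lambda=\lambda_D$, the quotient Aubry set is the space associated to $(\Sigma,2D)$.

\smallskip
\emph{Step 4. One Riemannian metric.}
Regard $\lambda$ as a further coordinate, without drift. On $M'=M\times\R/\pi\Z$, consider the potential
$$\mathcal V_D(\lambda,x)=\mathcal V(\lambda,x)+\frac{\sin^2(\lambda-\lambda_D)}{\cos^2\lambda_D}.$$
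By (\ref{pin}), $\mathcal V_D\geq\mathcal V(\lambda_D,x)+\frac12\sin^2(\lambda-\lambda_D)$, with equality at $\lambda=\lambda_D$. Hence all null orbits lie in the slice $\{\lambda=\lambda_D\}$, and projecting a path to this slice does not increase its action. By proposition \ref{null}, the quotient Aubry set of $L_{\nu\mathcal Z,\nu^2\mathcal V_D}$ is the space associated to $(\Sigma,2\nu D)$.

On ${\rm T}^*(M'\times\T^2)$, with momenta $(p,\mu)$, define
$$\hat H=\tfrac12|p|^2+\tfrac12|\mu|^2+\epsilon\mu_1\langle p,\mathcal Z\rangle-\epsilon^2\Big(\mu_1^2\,\mathcal V(\lambda,x)+(\mu_1\sin\lambda-\mu_2\cos\lambda)^2\Big).$$
This is a quadratic form in $(p,\mu)$, and it does not depend on $D$ or $\nu$. For small $\epsilon>0$ it is the Hamiltonian of a smooth Riemannian metric, which tends to the flat one as $\epsilon\to0$. For $\mu=(\nu/\epsilon)(1,\tan\lambda_D)$, the function $\hat H(\cdot,\cdot,\mu)$ is the Hamiltonian of $L_{\nu\mathcal Z,\nu^2\mathcal V_D}$, up to an additive constant. By proposition \ref{cyclic}, the quotient Aubry set of our metric in the class $[\mu\cdot d\varphi]$ is the space associated to $(\Sigma,2\nu D)$. By step 2, every compact $X$ with $\dimB X<s$ is obtained in this way.

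The torus has dimension $10n+12+\dim N\leq C(1+s)$.
\end{proof}

\begin{Rem}
By (\ref{exact}), the Peierls barrier in these examples equals $\frac12d_X$ on the Aubry set. Any function $u$ on the Aubry set with $u(y)-u(x)\leq h(x,y)$ extends to a $C^{1,1}$ critical subsolution \cite{Fathi,Bernard07}. So every $1$-Lipschitz function on $X$ is the restriction of a difference of two such subsolutions, and this difference is critical on the Aubry set. The Morse--Sard property considered in \cite{Sorrentino} thus cannot be deduced from the smoothness of the Hamiltonian.

We do not know the best constant $C$ in the Main Theorem. The proof relies on cut-off functions, and does not address the real-analytic classification.
\end{Rem}

\section{Proof of the Main Lemma.}\label{secmain}

The memory tests each digit of $\xi$ repeatedly, using an auxiliary variable $y\in(\bS^2)^n$. Every test begins by contracting $y$, so that its outcome does not depend on the initial value of $y$. It is undone afterwards. This is what allows infinitely many tests to share the same variable.

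We may assume that $R_j=\{(a_{j-1},a_j):a\in\Sigma\}$. Call a word \emph{admissible} if it is the beginning of an element of $\Sigma$. If $w$ is admissible of length $j-1$ and $(w_{j-1},e)\in R_j$, then $we$ is admissible, as one sees by splicing two elements of $\Sigma$.

\smallskip
\emph{Step 1. Testing one digit.}
Let $B=[-1,1]^2$ and $B'=[-3,3]^2$ in $\bS^2$. We use three kinds of diffeomorphisms of $\bS^2$.
\begin{itemize}
\item The contraction $\mathsf C$ is the time-one map of a vector field equal to $-(\log10)\,y$ on $B'$.
\item The shift $\mathsf S_t$, $t\in\T$, is the time-one map of $g(t)Y$. Here $g$ is smooth with $g(t)=t$ for $|t|\leq1/4$, and $Y$ is a vector field supported in the interior of $B$ and equal to $(1,0)$ on $[-\frac12,\frac12]^2$.
\item The horseshoe $\psi$ satisfies, for $e=0,1$,
$$\psi(y_1,y_2)=\Big(10y_1-e,\ \frac{y_2+e}{10}\Big)\quad\text{if }\ \Big|y_1-\frac e{10}\Big|\leq0.03,\ |y_2|\leq0.3.$$
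The two rectangles are disjoint, so are their images, and the affine maps preserve orientation. Hence we can take $\psi$ isotopic to the identity with support in the interior of $B$.
\end{itemize}
Each of these maps is the end of an isotopy from the identity, all of whose maps send $B$ into $B$. We make these isotopies stationary near their ends. They act on $(\bS^2)^n$ factor by factor, the shift $\mathsf S_\xi$ acting as $\mathsf S_{\xi_i}$ on the $i$-th factor. For $y\in(\bS^2)^n$, let $y^1\in\bS^n$ be the vector of first coordinates.

For $j\geq2$, put
$$\phi_{j,\xi}=\psi^{j-2}\circ\mathsf S_\xi\circ\mathsf C^{j+3}.$$
Let $G_j:(\bS^2)^n\to[0,1]$ be smooth, equal to $0$ where $y^1$ is within $1.2\cdot10^{-3}$ of $\iota(R_j)$ in the maximum norm, and equal to $1$ where this distance is at least $1.4\cdot10^{-3}$. We choose the $G_j$ from a finite list depending only on $n$. Let also $G_*:(\bS^2)^n\to[0,1]$ be smooth, equal to $0$ on $B^n$ and to $1$ outside $(-2,2)^{2n}$.

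\begin{Lem}\label{test}
Let $\zeta\in(B')^n$.
\begin{itemize}
\item[i)] If $\xi\in\iota(\Sigma)$, then $G_j(\phi_{j,\xi}\zeta)=0$.
\item[ii)] If $\xi\in Q(w)$, with $w$ admissible of length $j-1$, and $G_j(\phi_{j,\xi}\zeta)<1$, then $\xi\in Q'(w')$ for an admissible word $w'$ of length $j$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $\xi\in Q(w)$, with $w$ of length $j-1$. After the contractions and the shift we have $y^1=\xi+\delta$, where $|\delta|_\infty\leq3\cdot10^{-j-3}$. After $i\leq j-2$ applications of $\psi$ we have $y^1=10^i(\xi+\delta-\iota(w|i))$. This follows by induction: since $\xi\in Q(w|i+1)$, this point is within $0.03$ of $w_{i+1}/10$, and the second coordinates stay in $[-0.3,0.3]$. Thus
$$\big|(\phi_{j,\xi}\zeta)^1-10^{j-2}\big(\xi-\iota(w|j-2)\big)\big|_\infty\leq3\cdot10^{-5}.$$
If $\xi=\iota(a)$ with $a\in\Sigma$, the second term is within $10^{-2}/9$ of $\iota(a_{j-1}a_j)$, which gives i).

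In case ii), we obtain $(e,e')\in R_j$ such that $|\xi-\iota(w')|_\infty<1.43\cdot10^{-j-1}$, where $w'=(w|j-2)\,e\,e'$. Then $\xi\in Q'(w')\subset Q(w'|j-1)$. Hence $w'|j-1=w$, and $w'$ is admissible.
\end{proof}

\emph{Step 2. Loops of tests.}
Let $m_k=k!$, and $m_k=1$ for $k\leq0$. For $k\geq2$ we define a smooth loop of diffeomorphisms $\Psi_k(\tau,\xi)$ of $(\bS^2)^n$, with $\tau\in\T$. It consists of one \emph{slot} for each $j$ with $m_{k-1}<j\leq m_k$. In slot $j$, the loop first pauses at the identity. It then runs through the $2j+2$ isotopies which lead to $\phi_{j,\xi}$, each composed on the left of the map already reached. It pauses at $\phi_{j,\xi}$, and then retraces its way to the identity. Each pause and each isotopy takes a $\tau$-interval of the same length $1/N_k$, where $N_k\leq10m_k^2$.

Let $Y_k=\partial_\tau\Psi_k\circ\Psi_k^{-1}$. Define $W_k(\tau,y)$ to be $G_*(y)$ in the first pause of slot $j$ and $G_j(y)$ in the second, in both cases multiplied by a rescaled bump function of $\tau$. The bump is supported in the pause and equals $1$ on its middle half. Outside the pauses, put $W_k=0$. By construction and lemma \ref{test} i),
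\begin{equation}\label{pass}
\Psi_k(\tau,\xi)B^n\subset B^n,\qquad W_k\big(\tau,\Psi_k(\tau,\xi)\zeta\big)=0\quad\text{if }\xi\in\iota(\Sigma),\ \zeta\in B^n.
\end{equation}

We record three estimates, for derivatives in all the variables $(\tau,\xi,y)$. The constants $C$, $C_r$ may depend on $n$, but not on $\Sigma$.
\begin{itemize}
\item[(1)] The $C^r$ norms of $Y_k$ and $W_k$ are at most $C_rN_k^{r+1}$. Indeed, at each moment $Y_k$ is the generator of a single one of our isotopies, run at speed $N_k$.
\item[(2)] The $C^r$ norms of $\Psi_k^{\pm1}$ are at most $e^{C_rm_k}$. Indeed, these maps are compositions of at most $2m_k+2$ factors, and we can apply repeatedly
\begin{equation}\label{chain}
\|f\circ g\|_{C^r}\leq C_r\|f\|_{C^r}(1+\|g\|_{C^r})^r.
\end{equation}
\item[(3)] In slot $j$, the differential of $\Psi_k^{-1}$ has norm at most $CN_k\Lambda^j$, where $\Lambda\geq1$ is an \emph{absolute} constant. Indeed, on each factor $\bS^2$ we compose at most $2j+2$ maps from a family that does not depend on $n$.
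\end{itemize}
We put $\kappa=(100\Lambda)^{-2}$.

\smallskip
\emph{Step 3. The vector field and the potential.}
We build one system from the loops with $k$ even, and another from those with $k$ odd. The resulting gap between consecutive loops of one system is what makes it smooth. Fix a parity. In this step, the indices $i,k\geq2$ have this parity. Let
$$\varpi=\sum_i10^{-m_{i-1}},\qquad q_k=10^{m_{k-3}}\Big(-\sum_{i<k}10^{-m_{i-1}},\,1\Big)\in\Z^2,\qquad\eta_k=q_k\cdot(1,\varpi).$$
Then
\begin{equation}\label{eta}
10^{-m_{k-1}}\leq\eta_k\leq2\cdot10^{m_{k-3}-m_{k-1}}.
\end{equation}
On $\T^n\times\T^2\times(\bS^2)^n$, with coordinates $(\xi,\theta,y)$, let $\Omega$ be the constant vector field given by $\dot\theta=(1,\varpi)$, $\dot\xi=0$, $\dot y=0$. We regard $Y_k$ and $W_k$ as defined on this torus, by putting $\tau=q_k\cdot\theta$. Let
$$\gamma_k(\xi,\theta,y)=\big(\xi,\theta,\Psi_k(q_k\cdot\theta,\xi)y\big),\qquad\Gamma_k=\Gamma_{k-2}\circ\gamma_k,\qquad Z_k=(\Gamma_k)_*\Omega,$$
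with $\Gamma_0=\Gamma_1={\rm id}$. Since $(\gamma_k)_*\Omega=\Omega+\eta_kY_k$, the fields $Z_k$ are the partial sums of the first of the two series
$$Z^*=\Omega+\sum_k\eta_k\,(\Gamma_{k-2})_*Y_k,\qquad V^*=\sum_k\eta_k\,W_k\circ\Gamma_{k-2}^{-1}.$$

Call a sequence \emph{moderate} if it is at most $10^{o(m_{k-1})}$ as $k\to+\infty$, uniformly in $\Sigma$. The numbers $N_k$ and $|q_k|$ are moderate. By (1), so are the $C^r$ norms of $Y_k$ and $W_k$, for each $r$. By (2) and (\ref{chain}), the $C^r$ norms of $\Gamma_{k-2}^{\pm1}$ are at most $e^{C_rm_{k-2}}$, so they are moderate too. It follows from (\ref{eta}) that both series converge in $C^\infty$, with bounds independent of $\Sigma$, and that
\begin{equation}\label{tail}
|Z^*-Z_k|\leq10^{-m_{k+1}/2}\qquad\text{for large }k.
\end{equation}

Let $a\in\Sigma$ and $\mathcal B=\{\iota(a)\}\times\T^2\times B^n$. By (\ref{pass}), the compact sets $\Gamma_k\mathcal B$ decrease, and the $k$-th term of $V^*$ vanishes on $\Gamma_k\mathcal B$. Moreover $\Gamma_k\mathcal B$ is invariant under $Z_k$. Since $Z_k\to Z^*$, the intersection of these sets is non-empty, invariant under $Z^*$, and contained in $\{V^*=0\}$.

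Now let the two systems share the variable $\xi$, along which neither has a drift. This gives a vector field $Z$ on
$$P=\T^n\times\big(\T^2\times(\bS^2)^n\big)^2,\qquad\dim P=5n+4.$$
Let $V$ be the sum of the two potentials $V^*$ and of $U_{j_0}(\xi)$, where $j_0$ is given by the claim below. Property (M1) has just been proved.

\smallskip
\emph{Step 4. Proof of {\rm(M2)}.}

\begin{Claim}
There is $j_0$, depending only on $n$, such that the following holds for $j>j_0$. Suppose that a path has action $A$ and duration $t$ with $A+1/t\leq\kappa^j$, and that $\xi$ stays in the cell of an admissible word of length $j-1$. Then $\xi$ stays in the cell of an admissible word of length $j$.
\end{Claim}

\begin{proof}
We do not use the term $U_{j_0}$. Take $k$ with $m_{k-1}<j\leq m_k$, and let $x(\cdot)$ be the projection of the path to the system of the same parity as $k$. For large $j$, any fixed product of moderate quantities is at most $2^j$.

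Let $I$ be any time interval of length $2/\eta_k$ in the domain of the path. Such intervals exist, since $2/\eta_k\leq2\cdot10^j\leq t$. By the Cauchy--Schwarz inequality, (\ref{tail}) and $m_{k+1}\geq(k+1)j$, we have for large $j$
\begin{equation}\label{err}
\int_I|\dot x-Z_k(x)|\leq2(10\kappa)^{j/2}+2\cdot10^{j-(k+1)j/2}\leq(30\Lambda)^{-j}.
\end{equation}
So, during $I$, $\xi$ moves by less than $\frac12 10^{-j-1}$. Also, the phase $\tau=q_k\cdot\theta$ differs from an affine function $\bar\tau$ of time, with slope $\eta_k$, by at most $|q_k|(30\Lambda)^{-j}\leq1/(8N_k)$.

The function $\bar\tau$ makes two full turns, so it runs through the whole of slot $j$. During one such run, let $I'$ and $I''$ be the time intervals on which $\bar\tau$ is in the middle quarter of the first and of the second pause. Both have length $1/(4N_k\eta_k)$. On them $\tau$ is in the middle half of the pause, and between them it is in slot $j$.

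Write $\Gamma_k^{-1}x=(\xi,\theta,\zeta)$. The $k$-th term of $V^*$ equals $\eta_kG_*(\zeta)$ on $I'$ and $\eta_kG_j(\phi_{j,\xi}\zeta)$ on $I''$. Since $A\leq\kappa^j<1/(4N_k)$, there are $t'\in I'$ and $t''\in I''$ with
$$G_*(\zeta(t'))<1,\qquad G_j\big(\phi_{j,\xi(t'')}\zeta(t'')\big)<1.$$
In particular $\zeta(t')\in(-2,2)^{2n}$. Now
$$\frac{d}{dt}\big(\Gamma_k^{-1}x\big)-\Omega=D\Gamma_k^{-1}\big(\dot x-Z_k(x)\big).$$
On $[t',t'']$, estimate (3) bounds $\|D\Gamma_k^{-1}\|$ by a moderate multiple of $\Lambda^j$. By (\ref{err}), $\zeta$ moves by less than $1$ on this interval, so $\zeta(t'')\in(B')^n$.

Lemma \ref{test} ii) now gives $\xi(t'')\in Q'(w')$, with $w'$ admissible of length $j$. Hence $\xi$ stays in $Q(w')$ throughout $I$. The cells of length $j$ are disjoint, so overlapping intervals $I$ give the same word $w'$.
\end{proof}

Put $c_0=10^{-j_0-2}$, and suppose that $A+1/t\leq c_0\kappa^j$. Because of the term $U_{j_0}$, the path must meet the core of an admissible word of length $j_0$; otherwise $A\geq t>1$. It cannot reach the boundary of the corresponding cell, as this would cost at least $\frac12 10^{-j_0-1}>c_0$. This proves (M2) if $j\leq j_0$. If $j>j_0$, apply the claim successively to $j_0+1,\ldots,j$. The Main Lemma is proved.\qed

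\section{Proof of the existence of delay lines.}\label{secdelay}

We prove proposition \ref{delay}. Fix an integer $T\geq1$. None of the constants below depends on $T$.

\smallskip
\emph{Step 1. A counter.}
Fix $l$ such that $B:=2^l\geq1/\kappa$, and take $n=2l$. We read a letter of $\sA$ as a pair of digits in base $B$, so that an element of $\sA^\N$ is a pair $(p,p')$ of sequences of digits. Let $u(p)=\sum p_jB^{-j}$. For an integer $m\geq 2$, let $\Sigma$ be the set of pairs whose digits vanish after position $m$ and which satisfy
$$u(p')-u(p)\in\{0,B^{-m}\}.$$
This set is Markov, by the rule for carrying. Namely, each of the first $m$ letters has one of the three forms $(e,e)$, $(e,e+1)$, $(B-1,0)$. The first letter is not of the third form. A later one is of the third form if and only if its predecessor is of the second or third form.

Take the memory for $\Sigma$ given by the Main Lemma, and write $\xi=(\xi^1,\xi^2)\in\T^l\times\T^l$. Form the relay with no variable $z$ and with
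$$W=g(\s)\,\Delta(\xi_-^2-\xi_+^1)\,\Delta(\xi_-^1-\xi_+^2),\qquad\Delta(v)=\sum_i\sin^2\pi v_i.$$
Here $g\geq0$ is smooth, supported in $(0,1)$, and equal to $1$ on $[\frac14,\frac34]$. For $a=(p,p')$ and $b=(q,q')$ put
$$D(a,b)=c_4|u(p)-u(q)|,\qquad c_4=\min(c_0\kappa/4,\,1/200).$$

Let us check the hypotheses of lemma \ref{relay} ii), with $\vartheta=c_4B^{-m}$. The first one holds because $c_4B^{-j}\leq\e_{j+1}/4$. For (\ref{toll}), let $i\leq j$ be the largest index such that $p'|i=q|i$ or $p|i=q'|i$. Then $D(a,b)\leq c_4B^{-i}+\vartheta$. If $i=j$, the right-hand side of (\ref{toll}) is not positive. If $i<j$, each factor $\Delta$ compares points in two different cells of length $i+1$, so it is at least $10^{-2i-2}$. Since $B\geq100$, the crossing then has
$$\int K\geq\tfrac12\,10^{-2i-2}\geq c_4B^{-i},$$
as required.

Let $N_0$ and $N_1$ be the sets $\cR^-_{(p,p)}$ with $u(p)=0$ and with $u(p)=1-B^{-m}$, respectively. By lemma \ref{relay} ii), we can choose $m$ so large that
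\begin{equation}\label{slow}
\begin{gathered}
\text{every path between $N_0$ and $N_1$, in either direction,}\\
\text{of duration at most $T+2$ has action at least $c_4/2$.}
\end{gathered}
\end{equation}
On the other hand, let $(p,p')\in\Sigma$. The potential of $K_{a,b}$ vanishes identically when $b=(p,p')$ and $a$ is $(p,p)$ or $(p',p')$. By lemma \ref{relay} i), all points of $\cR^-_{(p,p)}$, $\cR^+_{(p,p')}$ and $\cR^-_{(p',p')}$ are equivalent. Counting from $0$ to $1-B^{-m}$, we conclude that all points of $N_0\cup N_1$ are equivalent.

From now on, $N$ denotes the whole configuration space $P\times P\times\bS$ of this relay, $z$ denotes a point of it, and $L_{Z',V'}$ denotes the relay itself. The torus $N$ does not depend on $T$, and by the Main Lemma $Z'$ and $V'$ are bounded in $C^\infty$. The letter $\s$ will denote a new variable.

\smallskip
\emph{Step 2. Entrance and exit.}
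Choose $0<r<1$ such that unit speed geodesics of length at most $r$ have action at most $c_4/8$. For $i=0,1$, let $f_i:N\to[0,1]$ vanish on $N_i$ and equal $1$ outside its $r$-neighborhood. Obtaining $f_i$ by convolution with a fixed kernel, we get $C^\infty$ bounds independent of $T$.

Fix smooth functions $\chi,\chi_0,\chi_1:\R\to[0,1]$ as follows. The first is supported in $(0,1)$ and equals $1$ on $[\frac15,\frac45]$. The other two are supported in $(\frac15,\frac25)$ and in $(\frac35,\frac45)$, respectively, and each equals $1$ on an interval of length $\frac1{10}$. Put
$$E_T=\chi(\s)Z'(z),\qquad W'=\chi(\s)V'(z)+\chi_0(\s)f_0(z)+\chi_1(\s)f_1(z).$$

A crossing of duration at most $T$ contains a piece which traverses $[\frac15,\frac45]$ without leaving it. If, along this piece, $z$ avoids the $r$-neighborhood of $N_0$ or that of $N_1$, the action is at least $\frac1{10}$. Otherwise we can add two short geodesics to a part of $z(\cdot)$ and apply (\ref{slow}), so the action is at least $c_4/4$. Hence iii) holds with $c_1=c_4/4$, for $W'$ and for every larger potential.

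A slow crossing is free. At $\s=0$, move $z$ slowly into $N_0$. Raise $\s$ slowly to $\frac12$, while $z$ follows $E_T$ inside $N_0$. At $\s=\frac12$, pass from $N_0$ to $N_1$ with small action. Then raise $\s$ slowly to $1$, while $z$ follows $E_T$ inside $N_1$. The way back is similar. We thus obtain closed paths $\gamma_i$ in $[0,1]\times N$, all based at one point $o\in\{0\}\times N$, which reach $\{\s=1\}$ and whose actions tend to $0$.

\smallskip
\emph{Step 3. Removing the other zeros.}
Let $\mathcal C$ be the set of points each of whose neighborhoods meets infinitely many $\gamma_i$. It is closed. Choose smooth functions $b_k\geq0$, with compact supports in the open set $((0,1)\times N)\setminus\mathcal C$, such that the sets $\{b_k>0\}$ cover it. The support of each $b_k$ meets only finitely many $\gamma_i$. So, after multiplying $b_k$ by a small constant, we may assume that
$$\|b_k\|_{C^{k+T}}\leq2^{-k},\qquad\int_{\gamma_i}b_k\,dt\leq2^{-k}\quad\text{for all }i.$$
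Put $W_T=W'+\sum_kb_k$. The added sum is smooth and has $C^T$ norm at most $1$. For each order of differentiation, only finitely many integers $T$ are smaller than it, so i) holds.

By dominated convergence, the actions of the $\gamma_i$ for the potential $W_T$ still tend to $0$. A zero of $W_T$ in $[0,1]\times N$ belongs to $\mathcal C$ or to one of the two ends. In the first case, the $\gamma_i$ pass arbitrarily close to it, with arbitrarily large $i$. In the second case, they all meet that end, within which motion is free. In both cases the zero can be joined for free to and from $o$. This proves ii), and completes the proof of proposition \ref{delay}.\qed

\end{document}
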